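# Pure Artin groups are residually torsion-free nilpotent, and affine Artin groups are residually finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pure subgroup of every Artin group is separated by representations in integral unitriangular groups. It is therefore residually torsion-free nilpotent, residually a finite p-group for every prime p, and bi-orderable. We also prove that every Artin group of affine type is virtually residually torsion-free nilpotent, hence residually finite. Both results come from a polynomial action of the Artin group on a Kac–Moody unipotent group, whose degrees we compute exactly.

## 1. Introduction

Let $A$ be the Artin group of a Coxeter matrix on a finite set, $W$ its Coxeter group, and $PA=\ker(A\to W)$ the pure Artin group.

For finite $W$, Marin [M1] deformed the action of $W$ on its reflecting hyperplanes into a family $R_h$ of representations of $A$. These representations see only the abelianization of $PA$. We study a nonlinear version of $R_h$, defined for infinite $W$ as well, which sees all of $PA$ through nilpotent quotients.

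### Previous results

Pure braid groups are residually torsion-free nilpotent (Falk–Randell [FR]), and so are right-angled Artin groups (Duchamp–Krob [DK]). Marin proved the same for pure Artin groups of spherical type, using the faithful Krammer representations, and for a few further groups [M2, M3]. In [M3] he describes the problem for general pure Artin groups as widely open.

Residual finiteness and virtual residual p-finiteness of Artin groups are also open problems; see [ELM]. Among affine types, residual finiteness is known for $\tilde A_n$ and $\tilde C_n$, which embed in braid groups, and in rank three [Sq]. I know of no earlier proof for $\tilde D_n$, $\tilde E_6,\tilde E_7,\tilde E_8$ or $\tilde F_4$.

In 2026 OpenAI proved the $K(\pi,1)$ conjecture [O2] and the faithfulness of a categorical action of every Artin group [O1]. That action does not itself provide nilpotent or finite quotients.

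### New results

**Theorem A.** *Let $A$ be any Artin group. For every $g\in PA\setminus\{1\}$ there is a homomorphism $\rho:PA\to \mathrm{UT}_N(\mathbb Z)$, for some $N$, with $\rho(g)\ne1$. In particular $PA$ is residually torsion-free nilpotent.*

**Theorem B.** *Every Artin group of affine type has a finite-index subgroup that is residually torsion-free nilpotent. In particular it is residually finite, Hopfian, and virtually residually p for every prime p.*

**Corollary C.** *Let $A$ be any Artin group.*

1. *$PA$ is bi-orderable, and residually a finite p-group for every prime p.*
2. *$A$ is virtually locally indicable, hence virtually left-orderable.*
3. *Every solvable subgroup of $A$ is polycyclic.*
4. *If $a\in A$ has infinite order and $a^m$ is conjugate to $a^n$, then $|m|=|n|$.*

The main step is Theorem 2.1. It shows that the degree of a certain polynomial attached to $g$ equals the size of a minimal complex in the categorical action. This transfers faithfulness to a polynomial action in which $PA$ is, up to signs, tangent to the identity.

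The proofs rely on the faithfulness theorem of the preprint [O1] and on the work of Kashiwara, Kim, Oh and Park on bosonic extensions [K1, K2]. Section 3 states what we use. We do not prove that all Artin groups are residually finite or linear.

## 2. Two actions

A *graph* $\Gamma$ has a finite vertex set $I$, no loops, and $a_{ij}\in\{0,1,2\}$ edges between $i$ and $j$. Its Artin group $A_\Gamma$ has generators $\sigma_i$ and labels $m_{ij}=2,3,\infty$ respectively.

### The polynomial action

Let $\mathfrak g$ be the Kac–Moody algebra over $\mathbb Q$ with Cartan matrix $(2\delta_{ij}-a_{ij})$, generators $e_i,f_i$, and root lattice $Q\supset Q_+$. Let $\mathfrak n=\bigoplus_\beta\mathfrak n_\beta$ be the subalgebra generated by the $f_i$, where $\mathfrak n_\beta=\mathfrak g_{-\beta}$. The automorphism
$$\tau_i=\exp(\operatorname{ad}f_i)\exp(-\operatorname{ad}e_i)\exp(\operatorname{ad}f_i)$$
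of $\mathfrak g$ preserves the ideal $\mathfrak n^{(i)}=\bigoplus_{\beta\neq\alpha_i}\mathfrak n_\beta$ of $\mathfrak n$.

Let $\mathcal O=\bigoplus_{\beta\in Q_+}\mathcal O_\beta$ be the graded dual of $U(\mathfrak n)$. For a commutative $\mathbb Q$-algebra $R$,
$$N(R):=\operatorname{Hom}_{\rm alg}(\mathcal O,R)=\exp\Big(\prod_\beta\mathfrak n_\beta\otimes R\Big).$$
Thus $\mathcal O$ is the polynomial ring on $\bigoplus\mathfrak n_\beta^*$. We give $\mathcal O_\beta$ the *degree* $\operatorname{ht}\beta$, and write $\mathfrak m=\mathcal O_{>0}$. Let $\mathcal O_{\mathbb Z}$ be the graded subring dual to the Kostant form of $U(\mathfrak n)$. Let $x_i\in\mathcal O_{\alpha_i}$ be dual to $f_i$.

Define a bijection of $N(R)$, natural in $R$, by
$$t_i(n)=\exp(af_i)\cdot\tau_i^{-1}\big(n\exp(-af_i)\big),\qquad a=x_i(n). \tag{1}$$
Then $T_i\varphi=\varphi\circ t_i$ is an automorphism of $\mathcal O$ that preserves $\mathfrak m$ and fixes $x_i$. In finite type, (1) is a form of the classical braid action on Stokes matrices, which is a limit of the quantum Weyl group action [DKP, Bo].

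### The categorical action

Replace each edge of $\Gamma$ by two opposite arrows $h,\bar h$, and write $s(h),t(h)$ for source and target. The zigzag algebra $Z$ has a basis consisting of idempotents $1_i$ of length 0, arrows of length 1, and loops $\theta_i$ of length 2. We have $h\bar h=\theta_{s(h)}$, and all other products of basis elements of positive length vanish.

Put $P_i=Z1_i$. Let $\mathcal K_\Gamma$ be the homotopy category of bounded complexes of finitely generated graded projective $Z$-modules. The shift $[1]$ lowers cochain degrees by one, and $\langle1\rangle$ raises internal degrees by one. The twists
$$B_iX=\operatorname{Cone}(P_i\otimes 1_iX\to X)$$
define an action $g\mapsto B_g$ of $A_\Gamma$ by autoequivalences [KhS, O1]. Every object has a minimal model, unique up to isomorphism, whose differential has no entries of length 0. We take $Z$, and the preprojective algebra below, over $\mathbb C$.

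**Theorem 2.1 (degree formula).** *The $T_i$ define an action $g\mapsto T_g$ of $A_\Gamma$ on $\mathcal O$ that preserves $\mathcal O_{\mathbb Z}$. Let $g\in A_\Gamma$ and $j\in I$. Suppose the minimal model of $B_gP_j$ contains $\nu_i$ shifted copies of $P_i$, and put $\nu=\sum\nu_i\alpha_i$. Then*
$$T_g(x_j)=\varphi+(\text{terms of degree}<\operatorname{ht}\nu),\qquad 0\ne\varphi\in\mathcal O_\nu .$$

## 3. Results we use

### 3.1. Categorical faithfulness [O1]

Let $\Gamma^+$ be $\Gamma$ with two new vertices $f,o$, joined by single edges to each other and to every vertex of $\Gamma$.

**(F1)** *If $g\in A_\Gamma$ and $B_gP_f\cong P_f$ in $\mathcal K_{\Gamma^+}$, then $g=1$.*

**(F2)** *Every Artin group $A$ embeds in some $A_\Gamma$, with $PA$ mapping into $PA_\Gamma$. If $A$ is of affine type, all components of $\Gamma$ can be taken to be affine Dynkin graphs.*

These statements are obtained from [O1] as follows. For a Coxeter matrix on $S$, Section 2 of [O1] constructs an algebra which, after rescaling its basis, is the zigzag algebra of a graph on $(S\sqcup\{f,o\})\times\Lambda$. Here $\Lambda$ is a finite set, and there are no edges within $\{s\}\times\Lambda$. The generator $\sigma_s$ acts by $\prod_{L\in\Lambda}B_{(s,L)}$.

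The stabilizer identity $H(S,1)=A_X$ of [O1, §1.2], taken with $X=\varnothing$, says that only the identity fixes all the objects $P_{(f,L)}$. For labels in $\{2,3,\infty\}$ the set $\Lambda$ is a point, and this is (F1).

In general, let $\Gamma$ be the full subgraph on $S\times\Lambda$. By the finite unfolding lemma of [O1, §2], the rule $\sigma_s\mapsto\prod_L\sigma_{(s,L)}$ defines a homomorphism $A\to A_\Gamma$. It sends each $\sigma_s^2$ into $PA_\Gamma$. It is injective because the faithful action factors through it. The Cartan matrices are intertwined by a map $v\mapsto(w_Lv_s)_{s,L}$ with all $w_L>0$. In affine type the Cartan matrix of $\Gamma$ therefore has a positive null vector, so its components are affine.

### 3.2. Crystals and preprojective algebras [KS, Sa]

Let $B(\infty)$ be the crystal of $U_q^-(\mathfrak g)$, with its usual and starred operators. If $\varepsilon_i(b)=0$, the *Saito reflection* $\mathcal S_i(b)$ is the element of the form $\tilde f_i^{\,k}\tilde e_i^{*\max}b$ that has weight $s_i\operatorname{wt}b$.

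Choose an orientation $\Omega$ of $\Gamma$. Put $\epsilon(h)=1$ for $h\in\Omega$, and $\epsilon(h)=-1$ otherwise. A module $M$ over the preprojective algebra $\Pi$ consists of spaces $M_i$ and maps $M_h$ such that, for every $i$, the composite
$$M_i\xrightarrow{\ \mathrm{out}=(M_h)\ }\widetilde M_i:=\bigoplus_{s(h)=i}M_{t(h)}\xrightarrow{\ \mathrm{in}=(\epsilon(h)M_{\bar h})\ }M_i$$
is zero.

**(KS)** *The irreducible components $\Lambda_b$ of the variety of nilpotent $\Pi$-modules of dimension vector $\nu$ are indexed by the $b\in B(\infty)$ of weight $-\nu$. For general $M\in\Lambda_b$,*
$$\varepsilon_i(b)=\dim\operatorname{coker}(\mathrm{in}),\qquad \varepsilon_i^*(b)=\dim\ker(\mathrm{out}).$$
*Replacing $M_i$ by $\operatorname{im}(\mathrm{in})$ gives a general module of $\Lambda_{\tilde e_i^{\max}b}$. Replacing $M_i$ by $M_i/\ker(\mathrm{out})$ gives a general module of $\Lambda_{\tilde e_i^{*\max}b}$.*

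In particular these two operations take modules with dense orbit to modules with dense orbit. A nilpotent module with $\operatorname{Ext}^1_\Pi(M,M)=0$ has an open orbit. This orbit is dense in a unique component, whose index we denote by $b(M)$.

### 3.3. Bosonic extensions [K1, K2]

Let $\mathcal O_q$ be the quantum unipotent coordinate ring over $\mathbb Q(q^{1/2})$. It is the graded dual of $U_q^-$, and is identified with $U_q^-$ by Lusztig's form. Its upper global basis $\{G^{\rm up}(b)\}$ spans a $\mathbb Z[q^{\pm1}]$-subalgebra that specializes to $\mathcal O_{\mathbb Z}$ at $q=1$. We again write $x_i$ for the element dual to $f_i$.

Let $\mathcal O_q[i]$ and $\mathcal O_q[i]^*$ be the annihilators of $f_iU_q^-$ and $U_q^-f_i$. They are spanned by the $G^{\rm up}(b)$ with $\varepsilon_i(b)=0$ and with $\varepsilon_i^*(b)=0$, respectively. Lusztig's symmetry $S_i=T'_{i,-1}$ restricts to an isometric algebra isomorphism $\mathcal O_q[i]\to\mathcal O_q[i]^*$ matching these bases [L1, §38; L2].

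The *bosonic extension* $\widehat{\mathcal A}$ is an algebra containing a copy $u\mapsto u^{(m)}$ of $\mathcal O_q$ for each $m\in\mathbb Z$. Ordered multiplication
$$\textstyle\bigotimes_m u_m\longmapsto\cdots u_1^{(1)}u_0^{(0)}u_{-1}^{(-1)}\cdots$$
identifies it, as a vector space, with the restricted tensor product $\mathcal O_q^{\otimes\mathbb Z}$.

Let $\widehat B$ be the set of sequences $\mathbf b=(b_m)_{m\in\mathbb Z}$ in $B(\infty)$ with almost all terms of weight zero. Put
$$|\mathbf b|=\sum_m\operatorname{ht}(-\operatorname{wt}b_m),\qquad E(\mathbf b)=\bigotimes_mG^{\rm up}(b_m).$$

**(K1)** *There are algebra automorphisms $\mathbf T_i$ of $\widehat{\mathcal A}$ satisfying the relations of $A_\Gamma$, with $\mathbf T_ix_i^{(m)}=x_i^{(m+1)}$ and $\mathbf T_iu^{(m)}=(S_iu)^{(m)}$ for $u\in\mathcal O_q[i]$.*

**(K2)** *There is a basis $\{G(\mathbf b)\}$ of $\widehat{\mathcal A}$ with*
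$$G(\mathbf b)\in E(\mathbf b)+\sum_{|\mathbf b'|<|\mathbf b|}\mathbb Z[q]\,E(\mathbf b').$$
*If $\mathbf b^j$ has the element of weight $-\alpha_j$ in position $0$ and is trivial elsewhere, then $G(\mathbf b^j)=x_j^{(0)}$.*

**(K3)** *We have $\mathbf T_iG(\mathbf b)=G(R_i\mathbf b)$, where $R_i$ is the bijection of $\widehat B$ given by*
$$(R_i\mathbf b)_m=(\tilde f_i^*)^{\varepsilon_i(b_{m-1})}\,\mathcal S_i(\tilde e_i^{\max}b_m).$$

These statements hold in every symmetrizable Kac–Moody type. The operators $R_i$ are due to Park [P]. In finite type, faithfulness of the $\mathbf T_i$ is proved in [K3]; we do not use this.

## 4. Twists act by the crystal operators

Write a minimal complex as $X=\bigoplus_iP_i\otimes V_i$, with each $V_i$ bigraded. Its differential has the form
$$d=\sum_h h\otimes d_h+\sum_i\theta_i\otimes\xi_i .$$
The *level* of a generator is the sum of its cochain and internal degrees. The $d_h$ preserve level, and the $\xi_i$ lower it by one. Since $Z$ vanishes in length at least 3, the equation $d^2=0$ says exactly that $\sum_{s(h)=i}d_{\bar h}d_h=0$ for all $i$. So the generators of level $\ell$, together with the maps $d_h$, form a complex $X^\ell$.

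On vectors of cochain degree $c$, put $M_h=(-1)^cd_h$ for $h\in\Omega$, and $M_h=d_h$ otherwise. Then
$$\sum_{s(h)=i}\epsilon(h)M_{\bar h}M_h=(-1)^c\sum_{s(h)=i}d_{\bar h}d_h .$$
This identifies complexes concentrated in level $\ell$ with finite-dimensional graded $\Pi$-modules. Let $M^\ell(X)$ be the module corresponding to $X^\ell$. It is nilpotent because it is graded.

The first lemma is an analogue of the rigidity of the cohomology sheaves of a spherical object [IU].

**Lemma 4.1.** *If $X=B_gP_j$, then $M=M^\ell(X)$ satisfies $\operatorname{Ext}^1_\Pi(M,M)=0$.*

*Proof.* Since $\Gamma$ has no loops, $\operatorname{Hom}(P_j,P_j[n+1]\langle n\rangle)=0$ for every $n$. The same therefore holds for $X$.

An extension of $X^\ell$ by $X^\ell[n]\langle n\rangle$ among complexes of level $\ell$ is given by a chain map $\eta:X^\ell\to X^\ell[n+1]\langle n\rangle$ with entries of length 1. Extend $\eta$ by zero to $X$. Its products with the $\theta_i\otimes\xi_i$ vanish, so it is a chain map $X\to X[n+1]\langle n\rangle$. Hence $\eta=d\kappa+\kappa d$ for some homotopy $\kappa$. Taking the entries of length 1 between the level $\ell$ parts shows that the length 0 part of $\kappa$ splits the extension.

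For $t\in\mathbb C^\times$, let $M_t$ be $M$ with the arrows outside $\Omega$ multiplied by $t$. With our signs, $X^\ell[n]\langle n\rangle$ corresponds to the grading shift $M_{(-1)^n}(n)$. We have shown that
$$\operatorname{Ext}^1_{\rm gr}\big(M,M_{(-1)^n}(n)\big)=0\quad\text{for all }n .$$
The case $n=0$ says that $M$ has an open orbit among graded modules. So $\{t:M_t\cong M\}$ is a Zariski open subgroup of $\mathbb C^\times$, and hence is all of $\mathbb C^\times$. Therefore $\operatorname{Ext}^1_\Pi(M,M)=\bigoplus_n\operatorname{Ext}^1_{\rm gr}(M,M(n))=0$. ∎

**Lemma 4.2.** *Let $X$ be minimal, and let $X'$ be the minimal model of $B_iX$. Then $V'_j=V_j$ as bigraded spaces for $j\neq i$. The modules $M=M^\ell(X)$ and $M'=M^\ell(X')$ agree away from $i$. At $i$,*
$$M_i'=\ker(\mathrm{in}_{M})\oplus\operatorname{coker}(\mathrm{in}_{M^{\ell-1}(X)}).$$
*The map $\mathrm{out}_{M'}$ is the inclusion on the first summand and zero on the second. Moreover $\mathrm{out}_{M'}\mathrm{in}_{M'}=\mathrm{out}_M\mathrm{in}_M$.*

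*Proof.* We compute with the unsigned maps $d_h$. Passing to the $M_h$ inserts signs that depend only on the arrow and the cochain degree. These are the same for $X$ and $X'$ and do not affect the assertions.

Put $\widetilde V=\bigoplus_{s(h)=i}h\otimes V_{t(h)}$. Then
$$1_iX=(1_i\otimes V_i)\oplus\widetilde V\oplus(\theta_i\otimes V_i).$$
Its differential is $(\mathrm{out},\xi_i)$ on the first summand and $\mathrm{in}$ on the second. In the cone, the generators that these three summands produce from level $\ell$ have levels $\ell-1$, $\ell$ and $\ell+1$.

Evaluation maps $P_i\otimes(1_i\otimes V_i)$ identically onto $P_i\otimes V_i\subset X$. Divide the cone by the contractible subcomplex generated by $P_i\otimes(1_i\otimes V_i)$. This identifies $v\in V_i$ with $(\mathrm{out}\,v,\ \theta_i\otimes\xi_iv)$.

The remaining generators are the $V_j$ for $j\ne i$, and $\widetilde V\oplus(\theta_i\otimes V_i)$ at $i$. The only entry of length 0 is $-\mathrm{in}:\widetilde V\to\theta_i\otimes V_i$. The entries of length 1 are:

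- the old maps $d_h$ away from $i$;
- the projections $\widetilde V\to V_{t(h)}$;
- the maps $(\mathrm{out},\xi_i)\circ d_{\bar h}:V_{t(h)}\to\widetilde V\oplus(\theta_i\otimes V_i)$, whose first components lie in $\ker(\mathrm{in})$.

Now cancel a complement of $\ker(\mathrm{in})$ in $\widetilde V$ against $\theta_i\otimes\operatorname{im}(\mathrm{in})$. The correction terms have length at least 2. The resulting complex is minimal and has $\ker(\mathrm{in})\oplus\operatorname{coker}(\mathrm{in})$ at $i$, with the stated levels and maps. ∎

By Lemma 4.1, for $X=B_gP_j$ we may define $\mathbf b(X)=\big(b(M^\ell(X))\big)_{\ell}\in\widehat B$.

**Proposition 4.3.** *For $X=B_gP_j$ we have $\mathbf b(B_iX)=R_i\mathbf b(X)$.*

*Proof.* The argument adapts the description of Saito reflections by reflection functors in [BK]. Write $\mathbf b(X)=(b_\ell)$ and $\mathbf b(B_iX)=(b'_\ell)$. Let in and out refer to $M=M^\ell(X)$.

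By Lemma 4.2 and (KS), $\varepsilon_i^*(b'_\ell)=\varepsilon_i(b_{\ell-1})$.

Put $a=\tilde e_i^{\max}b_\ell$ and $c=\tilde e_i^{*\max}b'_\ell$. Their general modules agree with $M$ away from $i$. At $i$ they have the spaces $\operatorname{im}(\mathrm{in})$ and $\ker(\mathrm{in})$, respectively. These dimensions add up to $\dim\widetilde M_i$, so $\operatorname{wt}c=s_i\operatorname{wt}a$.

The elements $\tilde e_i^{*\max}a$ and $\tilde e_i^{\max}c$ have the same general module. Its space at $i$ is $\operatorname{im}(\mathrm{out}\circ\mathrm{in})$, its incoming map is $\mathrm{out}\circ\mathrm{in}$, and its outgoing map is the inclusion. So these two elements are equal, and $c=\mathcal S_i(a)$. Hence
$$b'_\ell=(\tilde f_i^*)^{\varepsilon_i(b_{\ell-1})}\mathcal S_i(a).\qquad∎$$

Applying the proposition to $B_i^{-1}X$ gives the same statement for inverses. Since $\mathbf b(P_j)=\mathbf b^j$, (K2) and (K3) give
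$$\mathbf T_g\big(x_j^{(0)}\big)=G\big(\mathbf b(B_gP_j)\big)\qquad\text{for all }g\in A_\Gamma. \tag{2}$$

## 5. Proof of the degree formula

By (K2), the $E(\mathbf b)$ and the $G(\mathbf b)$ span the same $\mathbb Z[q^{\pm1}]$-lattice. By (K3), $A_\Gamma$ preserves it. Setting $q=1$ gives a linear action $\widehat T$ of $A_\Gamma$ on $\mathcal O_{\mathbb Z}^{\otimes\mathbb Z}$, and hence on $\mathcal O^{\otimes\mathbb Z}$. Let $\mu:\mathcal O^{\otimes\mathbb Z}\to\mathcal O$ be multiplication.

**Lemma 5.1.** $\mu\circ\widehat T_i=T_i\circ\mu$.

*Proof.* Let $u_m\in\mathcal O_q[i]$. By (K1), $\mathbf T_i$ sends $(x_i^{k_m}u_m)^{(m)}$ to $(x_i^{k_m})^{(m+1)}(S_iu_m)^{(m)}$. The product of these images in decreasing order of $m$ is already ordered. Hence
$$\mathbf T_i\Big(\bigotimes_m x_i^{k_m}u_m\Big)=\bigotimes_m\,(S_iu_m)\,x_i^{k_{m-1}}. \tag{3}$$

Take the $u_m$ in the upper global basis and set $q=1$. These elements become a basis of the annihilator $\mathcal O[i]$ of $f_iU(\mathfrak n)$. This is the ring of functions on $N$ that are left-invariant under the elements $\exp(af_i)$, so $\mathcal O=\bigoplus_kx_i^k\mathcal O[i]$. Since $T_ix_i=x_i$, it remains to show that the specialization $\bar S_i$ of $S_i$ agrees with $T_i$ on $\mathcal O[i]$.

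The subalgebra of $U_q^-$ corresponding to $\mathcal O_q[i]$ is generated by $q$-analogues of the elements $(\operatorname{ad}f_i)^kf_j$ with $j\neq i$ [L1, §38.1]. Their limits generate $U(\mathfrak n^{(i)})$, on which Lusztig's symmetry specializes to $\tau_i$. Because $S_i$ is an isometry,
$$(\bar S_iu)(\tau_iv)=u(v)\qquad\text{for }u\in\mathcal O[i],\ v\in U(\mathfrak n^{(i)}).$$
Also $\bar S_iu$ annihilates $U(\mathfrak n)f_i$, so it is right-invariant under the elements $\exp(af_i)$. Write $n=n'\exp(af_i)$ with $a=x_i(n)$. Then
$$(\bar S_iu)(n)=(\bar S_iu)(n')=u(\tau_i^{-1}n')=u(t_in).\qquad∎$$

*Proof of Theorem 2.1.* The map $\mu$ sends $\mathcal O_{\mathbb Z}^{\otimes\mathbb Z}$ onto $\mathcal O_{\mathbb Z}$. By Lemma 5.1, the $T_i$ satisfy the Artin relations, and the $T_i^{\pm1}$ preserve $\mathcal O_{\mathbb Z}$.

Let $\mathbf b=\mathbf b(B_gP_j)$. By (2), (K2) and Lemma 5.1,
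$$T_g(x_j)=\prod_\ell G^{\rm up}(b_\ell)\big|_{q=1}+(\text{terms of degree}<|\mathbf b|).$$
The product is nonzero because $\mathcal O$ is a domain. It lies in $\mathcal O_\nu$, because the dimension vectors of the modules $M^\ell(B_gP_j)$ add up to $\nu$. ∎

Give $\bigotimes_m\mathcal O_{\beta_m}$ the *alternating weight* $\sum_m(-1)^m\beta_m$. By (3), $\widehat T_i$ acts on alternating weights by $s_i$. So $PA_\Gamma$ preserves them. If the alternating weight is $\beta$, then $\sum_m\beta_m=\beta+2\sum_{m\text{ odd}}\beta_m$. Placing $\mathcal O_\beta$ in position 0 and applying Lemma 5.1, we obtain
$$T_g\,\mathcal O_\beta\subset\bigoplus_{\gamma\in\beta+2Q_+}\mathcal O_\gamma\qquad\text{for }g\in PA_\Gamma. \tag{4}$$

**Remark.** On the coordinates of the real roots, the linear part of $\widehat T_i$ sends $x_\beta^{(m)}$ to $\pm x_{s_i\beta}^{(m)}$ for $\beta\ne\alpha_i$, and $x_{\alpha_i}^{(m)}$ to $x_{\alpha_i}^{(m+1)}$. Up to signs, this is Marin's representation $R_h$ [M1, §5.3], with the shift in $m$ playing the role of $e^{\mathrm i\pi h}$.

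## 6. Proof of Theorem A

For $\chi\in\operatorname{Hom}(Q,\{\pm1\})$, let $D_\chi$ be the automorphism of $\mathcal O$ that acts on $\mathcal O_\beta$ by $\chi(\beta)$.

**Lemma 6.1.** *There is a homomorphism $g\mapsto\chi_g$ from $PA_\Gamma$ to $\operatorname{Hom}(Q,\{\pm1\})$ such that $T_g$ and $D_{\chi_g}$ agree on $\mathfrak m/\mathfrak m^2$.*

*Proof.* The action of $T_i$ on $\mathfrak m/\mathfrak m^2$ is the transpose of the derivative of (1) at the identity. That derivative is
$$\lambda_i(y)=\tau_i^{-1}(y-af_i)+af_i, \tag{5}$$
where $af_i$ is the component of $y$ in $\mathfrak n_{\alpha_i}$.

Let $\omega$ be the Chevalley involution, so that $\omega(f_i)=-e_i$. It commutes with $\tau_i$, and $\tau_i$ fixes $f_i-e_i$. Hence the isomorphism $y\mapsto y+\omega(y)$ from $\mathfrak n$ to $\mathfrak g^\omega$ carries $\lambda_i$ to $\tau_i^{-1}$.

The automorphism $\tau_i^2$ acts on $\mathfrak g_\beta$ by $(-1)^{(\alpha_i,\beta)}$. Its conjugates by products of the $\tau_j^{\pm1}$ also act by sign characters. The conjugates of the $\sigma_i^2$ generate $PA_\Gamma$, so $\chi_g$ exists for every $g\in PA_\Gamma$. It is determined by the action on the classes of the $x_j$, so it is unique and multiplicative in $g$. ∎

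By (4), $T_g$ commutes with every $D_\chi$ when $g\in PA_\Gamma$. Therefore
$$\rho(g)=D_{\chi_g}T_g$$
defines a homomorphism $PA_\Gamma\to\operatorname{Aut}(\mathcal O)$. Each $\rho(g)$ is an algebra automorphism that is trivial on $\mathfrak m/\mathfrak m^2$, and hence on every $\mathfrak m^k/\mathfrak m^{k+1}$.

Again by (4), $\rho(g)$ preserves the ideal $\mathcal O_{>d}$. It also preserves $\mathcal O_{\mathbb Z}$. We obtain a representation $\rho_d$ of $PA_\Gamma$ on the free abelian group of finite rank
$$\mathcal O_{\mathbb Z}/(\mathcal O_{\mathbb Z}\cap\mathcal O_{>d}).$$
Since $\mathfrak m^{d+1}\subset\mathcal O_{>d}$, the powers of $\mathfrak m$ induce a finite filtration of this group by direct summands, with trivial action on the quotients. In an adapted basis, $\rho_d$ takes values in some $\mathrm{UT}_N(\mathbb Z)$. Moreover $\bigcap_d\ker\rho_d=\ker\rho$.

By (F2), it suffices to prove Theorem A for the groups $A_\Gamma$. Apply the construction above to the graph $\Gamma^+$, and compose it with $PA_\Gamma\to PA_{\Gamma^+}$.

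Suppose that $g\in PA_\Gamma$ has $\rho_d(g)=1$ for all $d$. Then $T_g(x_f)=\pm x_f$. By Theorem 2.1, the minimal model of $B_gP_f$ is a single shifted copy of $P_f$. By Lemma 4.2, twists at vertices of $\Gamma$ do not change the bigraded space $V_f$, so the shift is zero. Thus $B_gP_f\cong P_f$, and $g=1$ by (F1). ∎

## 7. Proof of Theorem B

Being virtually residually torsion-free nilpotent passes to subgroups and to finite products. By (F2), we may therefore assume that $A=A_\Gamma$ with $\Gamma$ of type $\tilde A$, $\tilde D$ or $\tilde E$. In this section $\mathcal O$ is the ring attached to $\Gamma$ itself, with scalars extended to $\mathbb C$.

**Lemma 7.1.** *If $g\in A_\Gamma$ and $T_g(x_j)=x_j$ for all $j\in I$, then $g=1$.*

*Proof.* By Theorem 2.1, $B_gP_j$ is a shift of $P_j$ for all $j\in I$. This also holds in $\mathcal K_{\Gamma^+}$, which contains $\mathcal K_\Gamma$ as a full subcategory, compatibly with the twists.

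The functor $B_gB_jB_g^{-1}$ is the twist along $B_gP_j$, and shifting an object does not change its twist. So the commutator $[g,\sigma_j]$ fixes $P_f$, and it is trivial by (F1). Hence $g$ is central. Irreducible affine Artin groups have trivial centre [MS]. ∎

We now construct finite-dimensional families of points of $N$ that are invariant under the whole group $A_\Gamma$.

**Matrix form of the action.** Let $\mathring{\mathfrak g}$ be the underlying finite-dimensional simple Lie algebra, with negative nilpotent subalgebra $\mathring{\mathfrak n}$ and highest root $\vartheta$. Realize it faithfully by matrices, in such a way that transposition exchanges the Chevalley root vectors $E_\alpha$ and $E_{-\alpha}$. In the loop realization,
$$\mathfrak n=\mathring{\mathfrak n}\oplus z\,\mathring{\mathfrak g}[z],\qquad f_0=zE_\vartheta,\qquad e_0=z^{-1}E_{-\vartheta},$$
and $N(R)$ becomes a group of matrices over $R[[z]]$.

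For a rational matrix function $k$, put $k^*(z)=k(1/z)^{\mathsf T}$. Then $f_i^*=e_i$ for all $i\in I$. The Laurent polynomial matrix $\bar s_i=\exp(f_i)\exp(-e_i)\exp(f_i)$ induces $\tau_i$ by conjugation. It satisfies $\bar s_i^*=\bar s_i^{-1}$ and $\bar s_ie_i\bar s_i^{-1}=-f_i$. Formulas (1) and (5) therefore become
$$t_i(n)=k\,n\,k^*,\qquad k=\exp(af_i)\,\bar s_i^{-1}, \tag{6}$$
$$\lambda_i(y)=\bar s_i^{-1}y\,\bar s_i+a(e_i+f_i). \tag{7}$$

**Invariant families.** Put $w=(1+z)/(1-z)$. The points $z=0,\infty,1$ correspond to $w=1,-1,\infty$. Define finite-dimensional spaces
$$L_m=\{y\in\mathring{\mathfrak g}[w]:\ \deg y\le m,\ \ y^*=y,\ \ y|_{z=0}\in\mathring{\mathfrak n}\}.$$
We have $L_0=0$. Taylor expansion at $z=0$ embeds $L=\bigcup_mL_m$ in $\prod_\beta\mathfrak n_\beta$.

Fix $r,d\ge1$, and let $R=\mathbb C[\eta]/(\eta^{r+1})$. Put
$$Y_{r,d}=\Big\{\exp\Big(\sum_{m=1}^r\eta^my_m\Big):\ y_m\in L_{md}\Big\}\subset N(R).$$
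Equivalently, $Y_{r,d}$ consists of the elements $n=1+\sum_{m\ge1}\eta^mn_m$ of $N(R)$ such that

- each $n_m$ is rational in $z$, and $n_m^*=n_m$;
- each $n_m$ is regular on $\mathbb C^\times\setminus\{1\}$, with a pole of order at most $md$ at $z=1$.

Indeed, these two conditions are preserved by $\exp$ and $\log$. Regularity at $0$ holds because $n\in N(R)$, and regularity at $\infty$ follows by symmetry.

For $n\in Y_{r,d}$, the matrix $k$ in (6) and its inverse are Laurent polynomials in $z$, and $kk^*\equiv1\pmod\eta$. So $t_i(n)=knk^*$, which lies in $N(R)$, again satisfies the two conditions. The same holds for $t_i^{-1}(n)=k^{-1}n(k^*)^{-1}$. Thus $A_\Gamma$ acts on the right on the affine space $Y_{r,d}\cong\bigoplus_{m=1}^rL_{md}$, by polynomial automorphisms.

**A finite-index subgroup acts unipotently.** The action commutes with rescaling $\eta$. It is therefore homogeneous when $y_m$ is given weight $m$, and $t_i$ has the form
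$$y_m\longmapsto\lambda_i(y_m)+(\text{a polynomial in }y_1,\dots,y_{m-1}). \tag{8}$$
Taking $r=1$ shows that $\lambda_i$ preserves every $L_d$.

For $m\geq1$, the leading coefficient in $w$ embeds $L_m/L_{m-1}$ in $\mathring{\mathfrak g}$. The term $a(e_i+f_i)$ in (7) is regular at $z=1$. So $\lambda_i$ acts on $L_m/L_{m-1}$ by $\operatorname{Ad}\bar s_i(1)^{-1}$.

The automorphisms $\operatorname{Ad}\bar s_i(1)$ permute the Chevalley root vectors up to sign, so they generate a finite group. Hence the subgroup $A_0\subset A_\Gamma$ that acts trivially on all the quotients $L_m/L_{m-1}$ has finite index. It does not depend on $r$ or $d$.

By (8), in suitably ordered linear coordinates on $Y_{r,d}$, each element of $A_0$ changes each coordinate by a polynomial in the earlier ones. So $A_0$ acts by unitriangular matrices on the finite-dimensional space of polynomial functions of weight at most $r$. This space contains the coordinates. The image of $A_0$ in $\operatorname{Aut}(Y_{r,d})$ is therefore torsion-free nilpotent.

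**These actions separate elements.** First, $L$ surjects onto $\mathfrak n/z^k\mathring{\mathfrak g}[z]$ for every $k\geq 1$. To see this, choose $p\in\mathring{\mathfrak g}[w]$ with the prescribed jet at $w=1$ and zero jet at $w=-1$, and take $y=p+p^*$.

Suppose that $g$ acts trivially on every $Y_{r,d}$. Regard $\varphi=T_g(x_j)-x_j$ as a polynomial in finitely many coordinates of $\log n$. It vanishes at $\eta y$ modulo $\eta^{r+1}$, for all $y\in L$ and all $r$. So each of its homogeneous parts vanishes on $L$, and $\varphi=0$ by the surjectivity just proved. This holds for all $j$, so $g=1$ by Lemma 7.1.

Thus $A_0$ is residually torsion-free nilpotent. It is finitely generated, so it is residually p for every prime p by Gruenberg's theorem. Hence $A_\Gamma$ is residually finite. The same properties pass to the original affine Artin group, which is then Hopfian by Mal'cev's theorem. ∎

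## 8. Proof of Corollary C

**(1)** The groups $\mathrm{UT}_N(\mathbb Z)$ are bi-orderable and residually p. Both properties pass to subgroups of direct products.

**(2)** By [HW], $W$ has a finite-index subgroup $W_0$ that embeds in a right-angled Artin group, so $W_0$ is locally indicable. By Theorem A, so is $PA$. Local indicability is closed under extensions, so the preimage of $W_0$ in $A$ is locally indicable. It is left-orderable by the Burns–Hale theorem.

**(3)** Let $H\le A$ be solvable. By [O2], $A$ has finite cohomological dimension, so $H$ has finite Hirsch length.

The groups $\rho_d(H\cap PA)$ are finitely generated torsion-free nilpotent groups of bounded Hirsch length, and each surjects onto the previous one. These surjections are therefore eventually isomorphisms. The $\rho_d$ separate elements, so $H\cap PA$ is finitely generated nilpotent.

The quotient $H/(H\cap PA)$ is a solvable subgroup of the CAT(0) group $W$. It is therefore finitely generated and virtually abelian [BH, II.7.8]. Hence $H$ is polycyclic.

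**(4)** We may assume $m,n\neq0$. If the image of $a$ in $W$ has infinite order, compare translation lengths on the Davis complex.

Otherwise, use the action on $\mathcal O$ from Section 6, and replace $a$ by a power so that $a\in PA$ and $\chi_a=1$. Then $T_a=\rho(a)\ne1$. Let $r\ge2$ be maximal with $(T_a-1)\mathfrak m\subset\mathfrak m^r$. Then $T_a-1$ induces a nonzero homomorphism
$$\delta(a):\ \mathcal O_{\mathbb Z}\cap\mathfrak m\longrightarrow(\mathcal O_{\mathbb Z}\cap\mathfrak m^r)/(\mathcal O_{\mathbb Z}\cap\mathfrak m^{r+1}),$$
and $\delta(a^k)=k\,\delta(a)$ for all $k$.

The target is torsion-free and graded with finitely generated pieces, so it is free abelian. Hence there is a largest integer $c(a)\geq1$ dividing $\delta(a)$. The whole group $A$ preserves $\mathcal O_{\mathbb Z}$ and $\mathfrak m$, so $c$ is invariant under conjugation in $A$. Therefore $|m|\,c(a)=c(a^m)=c(a^n)=|n|\,c(a)$. ∎

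## References

- [BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- [BK] P. Baumann, J. Kamnitzer, *Preprojective algebras and MV polytopes*, Represent. Theory 16 (2012).
- [Bo] P. Boalch, *G-bundles, isomonodromy, and quantum Weyl groups*, IMRN (2002).
- [DK] G. Duchamp, D. Krob, *The lower central series of the free partially commutative group*, Semigroup Forum 45 (1992).
- [DKP] C. De Concini, V. Kac, C. Procesi, *Quantum coadjoint action*, J. Amer. Math. Soc. 5 (1992).
- [ELM] M. Escartín Ferrer, G. Leoni, C. Martínez Pérez, *Cohomology rings and p-local behavior of even Artin groups*, arXiv:2606.30558.
- [FR] M. Falk, R. Randell, *Pure braid groups and products of free groups*, Contemp. Math. 78 (1988).
- [HW] F. Haglund, D. Wise, *Coxeter groups are virtually special*, Adv. Math. 224 (2010).
- [IU] A. Ishii, H. Uehara, *Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces*, J. Differential Geom. 71 (2005).
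- [K1] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Global bases for bosonic extensions of quantum unipotent coordinate rings*, arXiv:2406.13160.
- [K2] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Braid symmetries on bosonic extensions*, arXiv:2408.07312.
- [K3] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Faithful action of braid group on bosonic extensions*, arXiv:2512.03425.
- [KhS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).
- [KS] M. Kashiwara, Y. Saito, *Geometric construction of crystal bases*, Duke Math. J. 89 (1997).
- [L1] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.
- [L2] G. Lusztig, *Braid group action and canonical bases*, Adv. Math. 122 (1996).
- [M1] I. Marin, *Reflection groups acting on their hyperplanes*, J. Algebra 322 (2009).
- [M2] I. Marin, *On the residual nilpotence of pure Artin groups*, J. Group Theory 9 (2006).
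- [M3] I. Marin, *Residual nilpotence for generalizations of pure braid groups*, arXiv:1111.5601.
- [MS] J. McCammond, R. Sulway, *Artin groups of Euclidean type*, Invent. Math. 210 (2017).
- [O1] OpenAI, *Parabolic intersections in Artin groups*, preprint, 23 September 2026, github.com/openai/math.
- [O2] OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint, 23 September 2026, github.com/openai/math.
- [P] E. Park, *Braid group action on extended crystals*, arXiv:2207.11644.
- [Sa] Y. Saito, *PBW basis of quantized universal enveloping algebras*, Publ. RIMS 30 (1994).
- [Sq] C. Squier, *On certain 3-generator Artin groups*, Trans. Amer. Math. Soc. 302 (1987).
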